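\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\defi}[1]{\textbf{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\av}[1]{[\![#1]\!]}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Directed stochastic sandpile models]{Avalanche Exponents and Scaling Limit for Directed Stochastic Sandpile Models}
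\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the avalanche exponents, in every dimension, of a general class of directed stochastic sandpile models containing the directed Manna model.

In dimension $1+1$, the duration and size of a stationary avalanche have tails asymptotic to multiples of $t^{-3/4}$ and $s^{-3/7}$. This proves the values $\tau_t=7/4$ and $\tau=10/7$ predicted in 2000 by Paczuski and Bassler and by Kloster, Maslov and Tang. All models in the class have the same scaling limit, the excursion measure of the equation $\partial_tu=\frac12\partial_x^2u+\one_{\{u>0\}}\dot W$. In dimension $2+1$, the tails have exact orders $t^{-1}(\log t)^{1/2}$ and $s^{-1/2}(\log s)^{1/4}$, and in higher dimensions they are of mean-field type. The proofs use the subadditivity of avalanches, martingales and a comparison of diffusions.
\end{abstract}

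\maketitle

\section{Introduction}

Sandpile models were proposed as systems which become critical without the tuning of any parameter~\cite{BTW}. Grains are added slowly, sites which hold too many grains topple, and sand leaves through the boundary. In the steady state, the avalanche caused by one grain should have a duration and a size governed by power laws, with exponents shared by large classes of toppling rules. Proofs of such statements are scarce. For the abelian sandpile they are available in dimensions five and higher~\cite{Hut}; see~\cite{BR} for the situation in lower dimensions. For stochastic models, recent progress on activated random walk in one dimension can be found in~\cite{HJJ,HJJM}.

Directed models, in which sand flows one way from a source to a sink, are natural examples of nonequilibrium systems with reservoirs. Dhar and Ramaswamy~\cite{DR} solved the directed sandpile with deterministic topplings. Directed stochastic models on a line reduce to a random walk~\cite{MZ,AR}. Ayyer, Schilling, Steinberg and Thi\'ery~\cite{ASST} analyzed two directed models on trees. They stressed how little is rigorously known about such systems beyond one dimension, and they singled out avalanche sizes and exponents as quantities one would like to compute.

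The basic stochastic example beyond lines and trees is the directed version of Manna's model~\cite{Manna} on the square lattice. Simulations place it outside the class of Dhar and Ramaswamy~\cite{PV}, because a site can topple many times in one avalanche. Paczuski and Bassler~\cite{PB} and Kloster, Maslov and Tang~\cite{KMT} derived the exponents $\tau_t=7/4$ for the duration and $\tau=10/7$ for the size by scaling arguments. The former also proposed a stochastic heat equation as a continuum description. These derivations are heuristic, and their conclusion has been questioned. Large simulations of a related rule by Alcaraz and Rittenberg~\cite{AR} gave $\tau_t=1.780\pm0.005$; see~\cite{AB} for a discussion of the discrepancy.

We prove the predicted exponents for a class of toppling rules which includes both the Manna rule and that of Alcaraz and Rittenberg. We obtain exact tail asymptotics, whose amplitudes depend on the rule only through one explicit constant, and we show that large avalanches have a universal scaling limit. In the upper critical dimension $2+1$ we find the logarithmic corrections. To our knowledge, none of these statements had been proved for any rule in the class.

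The layer-by-layer description of an avalanche and its martingale structure come from~\cite{PB,KMT}. What is missing there is control of the number of sites occupied by the avalanche, which is the quadratic variation of its mass. We obtain it from the Cauchy--Schwarz inequality, using the fact that the same quantity governs the $\ell^2$-norm of the avalanche. Subadditivity turns this estimate into a recursion for the survival probability. It also allows us to pass from macroscopic initial data to a single grain, although different parts of an avalanche are not independent.

To identify the limit we need uniqueness in law for a heat equation whose noise coefficient is discontinuous and degenerate. The duality of Mytnik~\cite{Myt} does not cover it (compare the discussion in~\cite{HO}), so we include a proof. It rests on the comparison method of Cox, Fleischmann and Greven~\cite{CFG}, which was applied to the stochastic heat equation in~\cite{JKM}. Lattice diffusions are also used to bound Laplace transforms from both sides, for a different equation, in~\cite{LXY}.

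Our models are abelian in the sense of Dhar~\cite{Dhar}. We do not treat rules in which a site sheds an arbitrarily large pile at once, and we do not compute the universal amplitudes.

Section~\ref{s.models} defines the models and states the results. Section~\ref{s.layers} describes an avalanche as a Markov chain. Section~\ref{s.tails} contains an upper bound on the duration in all dimensions and completes the proofs in dimensions $2+1$ and higher. In Section~\ref{s.spde} we derive the limiting equation in dimension $1+1$. In Section~\ref{s.exc} we construct the excursion measure and deduce the exponents.

\section{Definition of models and statement of results}\label{s.models}

Informally, the sandpile is a stack of layers, each a copy of $\Z^d$. Sand enters in the top layer. A site which reaches its threshold passes a random packet of grains to nearby sites of the next layer.

\begin{eg}\label{eg.manna}
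In the \defi{directed Manna model}, a site $(t,x)$ with $x\in\Z$ topples when it holds two grains. The two grains move independently to $(t+1,x)$ or $(t+1,x+1)$ with equal probability. In the stationary state the heights are independent fair bits. An added grain therefore sends sand to layer $1$ with probability $\frac12$. The two emitted grains then either land together, which forces a toppling, or land on two sites, at least one of which is occupied with probability $\frac34$. So sand reaches layer $2$ with probability $\frac12(\frac12+\frac12\cdot\frac34)=\frac7{16}$. We will show that it reaches layer $t$ with probability asymptotic to a constant times $t^{-3/4}$.
\end{eg}

We define the general model in Sections~\ref{ss.rules} and~\ref{ss.aval}. The results in dimension $1+1$ are in Sections~\ref{ss.exp} and~\ref{ss.limit}, and those in higher dimensions are in Section~\ref{ss.high}.

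\subsection{Toppling rules}\label{ss.rules}

The sites are the pairs $(t,x)$ with $t\in\{0,1,\dots\}$ and $x\in\Z^d$. Fix a \defi{threshold} $K\ge2$. A stable site has a height in $\{0,\dots,K-1\}$. A \defi{toppling rule} is a random vector $\xi=(\xi(y))_{y\in\Z^d}$ of nonnegative integers, with finitely many possible values, whose total $J=|\xi|:=\sum_y\xi(y)$ satisfies $1\le J\le K$ and $\P(J=K)>0$. Whenever an arriving grain raises the height of $(t,x)$ to $K$, the site \defi{topples}. A fresh copy of $\xi$ is drawn, the site loses $J$ grains, and $(t+1,x+y)$ receives $\xi(y)$ grains.

Let $p(y)=\E\xi(y)/\E J$, and let $g$ be the greatest common divisor of the possible values of $J$. We assume the following.
\begin{enumerate}
\item[(A1)] The differences of points of $\supp p$ generate $\Z^d$.
\item[(A2)] For each prime $q$ dividing $g$, there is a $y$ such that $\xi(y)\bmod q$ is not almost surely a function of $J$.
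\end{enumerate}
Condition (A1) is a choice of coordinates. Condition (A2) says that the rule is truly stochastic, and it is void if $g=1$. For $K=2$ it excludes the deterministic rule $\xi=\delta_0+\delta_1$ of~\cite{DR}, which has other exponents. It also excludes rules in which two grains always move together, so that an avalanche with a toppling never stops.

\subsection{Stationary avalanches}\label{ss.aval}

As grains arrive at a site, its height performs an irreducible Markov chain of period $g$ with stationary distribution
\[
\pi(h)=\P(J\ge K-h)/\E J,\qquad 0\le h<K.
\]
The product measure with marginal $\pi$ is invariant under adding a grain and stabilizing (see Section~\ref{ss.split}). This is the steady state of~\cite{PB,KMT,AR}. We start from it and add one grain at $(0,0)$. Let $\eta_t(x)$ be the number of grains received by $(t,x)$, so that $\eta_0=\delta_0$. The \defi{duration} and the \defi{size} of the avalanche are
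\[
T=\sup\{t\mid N_t>0\},\qquad S=\sum_{t\ge0}N_t,\qquad\text{where } N_t=|\eta_t|.
\]

\subsection{Exponents in dimension $1+1$}\label{ss.exp}

Let $d=1$. Let $\mathsf v$ and $D$ be the mean and the variance of $p$, let $\sigma^2$ be twice the variance of $\pi$, and put $\kappa=\sigma D^{1/4}$.

\begin{thm}\label{t.exp}
There are constants $c_T,c_S\in(0,\infty)$ such that, for every toppling rule with $d=1$ satisfying \textup{(A1)} and \textup{(A2)},
\[
\P(T>t)\sim c_T\,\kappa^{-1}\,t^{-3/4},\qquad \P(S>s)\sim c_S\,\kappa^{-4/7}\,s^{-3/7}
\]
as $t,s\to\infty$.
\end{thm}

The proof is given in Section~\ref{ss.final}. In the usual notation the tails are $t^{1-\tau_t}$ and $s^{1-\tau}$, so $\tau_t=7/4$ and $\tau=10/7$. The directed Manna model has $\kappa=1/2$. In the model of~\cite{AR}, $K=2$, $\P(J=2)=\mu\in(0,1)$, and the whole packet goes to one of two neighbors, chosen with probabilities $\alpha$ and $1-\alpha$. Here $g=1$, $\sigma^2=2\mu/(1+\mu)^2$ and $D=\alpha(1-\alpha)$. Thus the measured value $1.780$ is not the asymptotic exponent.

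\begin{rem}
The size is often taken to be the number $S'$ of topplings. Listing the topplings layer by layer, $S-1$ is the sum of the first $S'$ terms of a sequence of independent copies of $J$. Large deviations of such sums are exponentially unlikely, so Theorem~\ref{t.exp} gives $\P(S'>s)\sim\P(S>s\,\E J)$.
\end{rem}

\subsection{The scaling limit}\label{ss.limit}

Let $\gamma_t$ be the centered Gaussian density of variance $t$, and let $C_c^+$ be the set of nonnegative continuous functions on $\R$ with compact support. The equation of Paczuski and Bassler is
\begin{equation}\label{e.spde}
\partial_tu=\tfrac12\partial_x^2u+\one_{\{u>0\}}\dot W,\qquad u(0,\cdot)=f\in C_c^+.
\end{equation}
A \defi{solution} is a continuous nonnegative process $u$, adapted to a filtration for which $W$ is a space-time white noise, such that
\[
u(t,x)=(\gamma_t*f)(x)+\int_0^t\!\!\int\gamma_{t-s}(x-y)\one_{\{u(s,y)>0\}}\,W(ds,dy).
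\]
We show in Section~\ref{s.spde} that a solution exists and is unique in law. Let $\Phi$ be the set of nonnegative smooth functions on $\R^2$ with compact support. For $\varphi\in\Phi$ put
\[
\G(f,\varphi)=\E\bigl[1-e^{-\ip{u,\varphi}}\bigr],\qquad\ip{u,\varphi}=\int_0^\infty\!\!\int u\varphi\,dx\,dt.
\]

For real $n\ge1$ define the scales
\[
a=\sigma D^{-1/4}n^{1/4},\qquad b=(Dn)^{1/2},\qquad L=ab=\kappa n^{3/4},
\]
and the \defi{rescaled avalanche}
\[
\mu_n=\frac1{nL}\sum_{t,x}\eta_t(x)\,\delta_{(t/n,\,(x-t\mathsf v)/b)}.
\]
It is an element of the space $\mathcal M$ of finite measures on $[0,\infty)\times\R$, with the weak topology. For $\mu\in\mathcal M$, let $|\mu|$ be the total mass and let $T(\mu)$ be the supremum of the time coordinate on $\supp\mu$. Then $T(\mu_n)=T/n$ and $|\mu_n|=S/(nL)$.

\begin{thm}\label{t.limit}
There is a nonzero $\sigma$-finite measure $\NN$ on $\mathcal M\setminus\{0\}$, the same for all rules as in Theorem~\ref{t.exp}, with the following properties.
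\begin{enumerate}
\item If $F$ is bounded, continuous and zero near $0\in\mathcal M$, then $L\,\E F(\mu_n)\to\int F\,d\NN$ as $n\to\infty$.
\item The law of $\mu_n$ given $T>n$ converges weakly to $\NN(\,\cdot\mid T(\mu)>1)$.
\item $\NN$ is the excursion measure of \eqref{e.spde}: for $\varphi\in\Phi$,
\[
\int\bigl(1-e^{-\ip{\mu,\varphi}}\bigr)\,d\NN=\lim\frac{\G(f,\varphi)}{\|f\|_1},
\]
where $\|f\|_1\to0$ and the support of $f$ shrinks to the origin.
\end{enumerate}
The constants in Theorem~\ref{t.exp} are $c_T=\NN(T(\mu)>1)$ and $c_S=\NN(|\mu|>1)$.
\end{thm}

This theorem is also proved in Section~\ref{ss.final}.

\subsection{Higher dimensions}\label{ss.high}

We write $\asymp$ for equality up to positive constant factors.

\begin{thm}\label{t.high}
Assume \textup{(A1)} and \textup{(A2)}, and let $t,s\ge2$. If $d=2$, then
\[
\P(T>t)\asymp t^{-1}(\log t)^{1/2},\qquad\P(S>s)\asymp s^{-1/2}(\log s)^{1/4}.
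\]
If $d\ge3$, then $\P(T>t)\asymp t^{-1}$ and $\P(S>s)\asymp s^{-1/2}$.
\end{thm}

The proof is in Section~\ref{ss.highproof}. It also shows that for $d=2$ the mean number of grains per visited site in layer $t$ has order $(\log t)^{1/2}$. In~\cite{KMT} this growth was described as logarithmic.

\section{Avalanches layer by layer}\label{s.layers}

From now on we shift layer $t$ by $-t$ times the mean of $p$. Then $p$ has mean zero, and each layer is a coset of $\Z^d$. We allow any finite initial configuration $\eta_0=\eta$ on any coset, and then write $\P_\eta$ and $\E_\eta$. The letters $c,C$ denote positive constants which may depend on the rule and may change from line to line.

\subsection{Subadditivity}\label{ss.split}

For a given site, let $h_j$ be its height after $j$ arrivals, and let $\xi_j$ be the packet emitted at the $j$th arrival, with $\xi_j=0$ if there is no toppling. Since $h_0$ has law $\pi$, the sequence $(h_{j-1},\xi_j)_{j\ge1}$ is stationary. The sequences at different sites are independent. With $\Xi_m=\xi_1+\dots+\xi_m$, the avalanche is the Markov chain
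\begin{equation}\label{e.chain}
\eta_{t+1}(z)=\sum_x\Xi^{(t,x)}_{\eta_t(x)}(z-x).
\end{equation}
Let $\F_t$ be generated by the sequences in the layers above layer $t$, so that $\eta_t$ is $\F_t$-measurable. Given $\F_t$, the final heights $h_{\eta_t(x)}$ in layer $t$ are independent with law $\pi$. This proves the invariance of the product measure.

\begin{lem}\label{l.split}
The avalanche started from $\eta+\eta'$ is a sum $\eta_t+\eta_t'$, where $(\eta_t)$ and $(\eta'_t)$ have the laws of the avalanches started from $\eta$ and from $\eta'$.
\end{lem}

\begin{proof}
Define $\eta_t$ by \eqref{e.chain}. Define $\eta'_{t+1}$ in the same way from the packets $\xi_j$ with $\eta_t(x)<j\le\eta_t(x)+\eta'_t(x)$. The sum satisfies \eqref{e.chain}. Given $\F_t$, the sequences in layer $t$ shifted by $\eta_t(x)$ have their original joint law, by stationarity. So $\eta'_t$ has the right transition probabilities.
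\end{proof}

The two summands are not independent, but union bounds apply. With $\theta(t)=\P(T\ge t)$, we get
\begin{equation}\label{e.sub}
\P_\eta(T\ge t)\le|\eta|\,\theta(t),\qquad
\P_\eta(\eta_t(x)>0)\le\sum_y\eta(y)\,\P(\eta_t(x-y)>0).
\end{equation}

\subsection{The noise}

Conservation of sand gives $|\Xi_m|=m+h_0-h_m$. Hence
\[
\Xi_m-mp=(h_0-h_m)\,p+R_m,\qquad R_m=\sum_{j\le m}(\xi_j-|\xi_j|\,p).
\]
Here $R_m$ is a martingale in $m$ with bounded increments, and its entries sum to zero. Put $V(m)=\E(h_0-h_m)^2$, so that $V(0)=0$ and $V\le K^2$. For a function $\psi$, let $P\psi(x)=\sum_yp(y)\psi(x+y)$, and let $|\nabla\psi|(x)$ be the oscillation of $\psi$ on $x+\supp p$. The \defi{noise} $\zeta_t=\eta_{t+1}-p*\eta_t$ satisfies
\begin{equation}\label{e.noise}
\ip{\zeta_t,\psi}=\sum_x\bigl(h_0-h_{\eta_t(x)}\bigr)P\psi(x)+\sum_x\ip{R_{\eta_t(x)},\psi(x+\cdot)},
\end{equation}
where $h$ and $R$ are those of the site $(t,x)$. Given $\F_t$, all terms are centered and different sites are independent. The two terms at $x$ have variances $V(\eta_t(x))P\psi(x)^2$ and at most $C\eta_t(x)|\nabla\psi|(x)^2$. In particular $N_t$ is a martingale, $\E_\eta\eta_t=p_t*\eta$ with $p_t=p^{*t}$, and
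\begin{equation}\label{e.varlow}
\E[\ip{\zeta_t,\psi}^2\mid\F_t]\ge\sum_x\Bigl(\tfrac12V(\eta_t(x))P\psi(x)^2-C\eta_t(x)|\nabla\psi|(x)^2\Bigr).
\end{equation}
Each arrival releases at most $K$ grains, so we also have the deterministic bounds
\begin{equation}\label{e.det}
N_{t+1}\le KN_t,\qquad\eta_{t+1}\le C\,p*\eta_t.
\end{equation}

We use the local central limit theorem and its standard consequences~\cite[Chapter~2]{LL}, in particular $p_i\le C(1+i)^{-d/2}$ and $\sum_x|\nabla p_i|(x)^2\le C(1+i)^{-d/2-1}$. Iterating the definition of $\zeta$ gives
\begin{equation}\label{e.mild}
\eta_t=p_j*\eta_{t-j}+\sum_{i<j}p_i*\zeta_{t-1-i},\qquad0\le j\le t.
\end{equation}
The terms of the sum are orthogonal, and by \eqref{e.noise}
\begin{equation}\label{e.varup}
\E\bigl[(p_i*\zeta_s)(x)^2\mid\F_s\bigr]\le C\sum_y\Bigl(p_{i+1}(x-y)^2\one_{\{\eta_s(y)>0\}}+e_i(x-y)\eta_s(y)\Bigr),
\end{equation}
where $e_i\ge0$ and $\sum_ye_i(y)\le(1+i)^{-d/2-1}$.

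Condition (A2) is used only in the next lemma.

\begin{lem}\label{l.nondeg}
The following hold.
\begin{enumerate}
\item There is a $y_0$ such that $\E[V(\eta_{t+1}(x+y_0))\mid\F_t]\ge c\,\one_{\{\eta_t(x)>0\}}$.
\item As $m\to\infty$, $V(m)=2\Var(h_0)+\sum_\omega c_\omega\omega^m+o(1)$, where $\omega$ runs over the $g$th roots of unity other than $1$. For each such $\omega$ there are a $y_\omega$ and a function $\eps(m)\to0$ with
$\bigl|\E[\omega^{\eta_{t+1}(x+y_\omega)}\mid\F_t]\bigr|\le\eps(\eta_t(x))$.
\end{enumerate}
\end{lem}

\begin{proof}
The expansion of $V$ is the Perron--Frobenius theorem for the height chain. Given $\omega$, choose a prime $q$ dividing its order. By (A2) there are $y_\omega$ and $j_0$ such that $\xi(y_\omega)\bmod q$ is not constant given $J=j_0$. Then $|\E[\omega^{\xi(y_\omega)}\mid J=j_0]|<1$. Given all the heights, the packets are independent. The number of topplings with $J=j_0$ among the first $m$ arrivals tends to infinity, and (2) follows.

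For (1), suppose first that $g=1$. Then $V(m)$ has a positive limit. If $V(m)=0$ for some $m\ge1$, then $V$ vanishes at all multiples of $m$, which is impossible. So $V(m)\ge c$ for $m\ge1$, and any $y_0\in\supp p$ works.

If $g>1$, then $h_m\equiv h_0+m\pmod g$, so $V(m)\ge1$ unless $g$ divides $m$. Take $q$, $j_0$ and $y_0=y_\omega$ as above. With probability $\pi(K-1)\P(J=j_0)$, the first grain at $x$ causes a toppling with $J=j_0$. Given this event and all other packets, $\eta_{t+1}(x+y_0)$ is not divisible by $q$ with probability at least $c$.
\end{proof}

\section{Tail bounds}\label{s.tails}

In this section $\eta_0=\delta_0$. Let $A_t$ be the number of sites with $\eta_t(x)>0$, and let
\[
\Gamma(t)=\sum_{0\le j\le t}(1+j)^{-d/2}.
\]
Thus $\Gamma(t)$ has order $\sqrt t$, $\log t$ and $1$ for $d=1$, $d=2$ and $d\ge3$, respectively.

\subsection{The upper bound on the duration}

\begin{prop}\label{p.upper}
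For all $d\ge1$ and $t\ge1$, we have $\theta(t)\le C\sqrt{\Gamma(t)}/t$.
\end{prop}

\begin{proof}
Let $t$ be an integer, let $\ell\ge1$, and let $\tau$ be the first time $s$ with $N_s>\ell$. Put
\[
\A=\E\sum_{s<\tau}A_s,\qquad B=\E\sum_{s\le t,\,s<\tau}N_s,\qquad Q=\E\sum_{s\le t,\,s<\tau}\ \sum_x\eta_s(x)^2.
\]
The conditional variance of $N_{s+1}-N_s$ is $\sum_xV(\eta_s(x))$. The martingale $N$ stopped at $\tau+1$ has mean $1$ and is bounded by $K^2\ell$. So Lemma~\ref{l.nondeg}(1) gives
\[
\A\le C\,\E\sum_{s<\tau}(N_{s+2}-N_{s+1})^2\le C\ell.
\]
On $\{s<\tau\}$, we may multiply each $\zeta_{s'}$ in the expansion \eqref{e.mild} of $\eta_s$ by $\one_{\{s'<\tau\}}$, and the terms remain orthogonal. Summing \eqref{e.varup} over space and time then gives
\[
Q\le C\bigl(\Gamma(t)+\Gamma(t)\A+B\bigr)\le C\bigl(\Gamma(t)\ell+B\bigr).
\]
By Cauchy--Schwarz, $B^2\le\A Q$. Hence $B\le C_1\ell\sqrt{\Gamma(t)}$. Since $\E[N_s;s<\tau]$ is nonincreasing in $s$, we obtain $\E[N_t;t<\tau]\le C_1\ell\sqrt{\Gamma(t)}/t$.

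Now Doob's inequality, the Markov property and \eqref{e.sub} give
\[
\theta(2t)\le\P(\tau\le t)+\E[N_t;t<\tau]\,\theta(t)\le\frac1\ell+\frac{C_1\ell\sqrt{\Gamma(t)}}t\,\theta(t).
\]
For large $t$ take $\ell=t/(4C_1\sqrt{\Gamma(t)})$. Then $\vartheta(t)=t\theta(t)/\sqrt{\Gamma(t)}$ satisfies $\vartheta(2t)\le\frac12\vartheta(t)+8C_1$. So $\vartheta$ is bounded on powers of $2$, and the claim follows because $\theta$ is nonincreasing.
\end{proof}

\subsection{The upper critical dimension}

Let $\bar A(t)=\E A_t\le1$. By \eqref{e.sub}, $\bar A(s+t)\le\E N_s\,\bar A(t)=\bar A(t)$, so $\bar A$ is nonincreasing. The next proof is a local version of the previous one, carried out over $\log t$ dyadic scales at once.

\begin{prop}\label{p.log}
If $d=2$, then $\bar A(t)\le C(\log t)^{-1/2}$ for $t\ge2$.
\end{prop}

\begin{proof}
It suffices to show that, for large integers $t$,
\begin{equation}\label{e.rec}
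\bar A(t^3+t)\le\tfrac14\bar A(t)+C(\log t)^{-1/2}.
\end{equation}
Indeed, $\log(t^3+t)\le4\log t$, so $\bar A(t)\sqrt{\log t}$ stays bounded under iteration of $t\mapsto t^3+t$, and monotonicity handles the other values of $t$.

Let $\beta(z)=\P(\eta_t(z)>0)/\bar A(t)$. This is a probability vector supported in $|z|\le Ct$. Put $\Psi_j=p_j*\beta$. For $j\ge t^2/2$ we have
\begin{equation}\label{e.Psi}
\Psi_j\le\frac Cj,\qquad\sum_z|\nabla\Psi_j|(z)^2\le\frac C{j^2},\qquad\sum_z|z|^2\Psi_j(z)\le Cj.
\end{equation}
Moreover, for fixed $r$ and large $t$, $\Psi_j(z)\ge c_r/j$ when $|z|\le r\sqrt j$.

Throughout the proof, $s$ and $j$ are related by $s+j=t^3$. For $x$ in layer $t^3+t$, the process $M_s(x)=(\Psi_j*\eta_s)(x)$ is a martingale. We have $\sum_xM_0(x)=1$, and $M_{s+1}(x)\le CM_s(x)$ by \eqref{e.det}. Let $\ell=\eps\sqrt{\log t}\ge1$, with $\eps$ to be chosen. Let $\tau(x)$ be the first $s$ with $M_s(x)>\ell$, and put
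\[
m_s=\sum_x\E[M_s(x);s<\tau(x)].
\]
By \eqref{e.sub}, $\P(\eta_{t^3+t}(x)>0\mid\F_{t^3})\le\bar A(t)M_{t^3}(x)$. Hence $\bar A(t^3+t)\le1/\ell+\bar A(t)\,m_{t^3}$. So \eqref{e.rec} holds unless $m_{t^3}>\frac14$. Assume the latter. Then $m_s>\frac14$ for all $s$, and we derive a contradiction.

\smallskip
\noindent\textbf{Claim 1}: For each fixed $r$,
\[
\A_r:=\sum_{j=t^2}^{t^3}j^{-2}\sum_{x,y:\,|x-y|\le r\sqrt j}\P\bigl(\eta_s(y)>0,\ s<\tau(x)\bigr)\le C_r\ell.
\]
Apply \eqref{e.varlow} to $M_{s+2}(x)-M_{s+1}(x)$, and use Lemma~\ref{l.nondeg}(1) and the lower bound on $\Psi_{j-1}$. By \eqref{e.Psi}, the gradient terms contribute at most $C\sum_jj^{-2}$. Therefore
\[
\A_r\le C_r\Bigl(1+\sum_x\E M_{(\tau(x)+1)\wedge t^3}(x)^2\Bigr)\le C_r\ell.
\]

\smallskip
Fix $r$ so large that $\Psi_j$ has mass at most $\frac18$ outside $|z|\le r\sqrt j$. For random variables $F\ge0$ indexed by $s,x,y$, write
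\[
\av F=\sum_{t^2\le j\le t^3/2}j^{-2}\sum_{x,y:\,|x-y|\le r\sqrt j}\E[F;\,s<\tau(x)].
\]
The pairs with $|x-y|\le r\sqrt j$ contribute at least $\frac18$ to $m_s$. Since $\Psi_j\le C/j$, it follows that
\begin{equation}\label{e.Blow}
\av{\eta_s(y)}\ge c_1\log t.
\end{equation}

Let $r'\ge r+1$, and call a site $y'$ \defi{near} if $|x-y'|\le r'\sqrt j$. By \eqref{e.mild}, $\eta_s(y)=U'+U''+Z$. Here $U'$ and $U''$ are the contributions to $(p_j*\eta_{s-j})(y)$ from near sites and from the other sites, and $Z=\sum_{i<j}(p_i*\zeta_{s-1-i})(y)$. Chebyshev's inequality for $p_j$ gives $\av{U''}\le Cr^2(r'-r)^{-2}\log t$. We fix $r'$ so that this is at most $\frac12c_1\log t$. From now on constants may depend on $r$ and $r'$, but not on $\eps$. On $\{s<\tau(x)\}$ we have $U'\le CM_{s-j}(x)\le C\ell$.

\smallskip
\noindent\textbf{Claim 2}: $\av{Z^2}\le C\ell\log t$.

Multiply the $i$th term of $Z$ by $\one_{\{s'<\tau(x)\}}$, where $s'=s-1-i$, and apply \eqref{e.varup} with summation variable $y'$. For each $j$ and $y$ there are $O(j)$ choices of $x$. So the terms containing $e_i$ contribute $O(1/j)$ for each $j$.

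For the terms containing $p_{i+1}^2$ with $y'$ not near, bound the indicator by $\eta_{s'}(y')$ and use
\[
\sum_{|z|>\sqrt j}p_{i+1}(z)^2\le\frac C{1+i}\cdot\frac{1+i}j=\frac Cj.
\]
Summed over $i<j$, these terms also contribute $O(1/j)$ for each $j$.

For near $y'$, use $\sum_yp_{i+1}(y-y')^2\le C/(1+i)$. The index corresponding to $s'$ is $j+1+i\in(j,2j]$. So these terms contribute at most $C\A_{r'}\log t$ in total, and Claim~2 follows from Claim~1.

\smallskip
Finally, $\eta_s(y)\le\one_{\{\eta_s(y)>0\}}(U'+|Z|)+U''$. By \eqref{e.Blow}, Cauchy--Schwarz and the two claims,
\[
\tfrac12c_1\log t\le C\ell\A_r+\A_r^{1/2}\av{Z^2}^{1/2}\le C(\eps^2+\eps)\log t.
\]
This is false if $\eps$ is small enough.
\end{proof}

\subsection{Exponents in higher dimensions}\label{ss.highproof}

\begin{proof}[Proof of Theorem~\ref{t.high}]
By Proposition~\ref{p.log} for $d=2$, and by $\bar A\le1$ for $d\ge3$,
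\begin{equation}\label{e.second}
\frac1{\theta(t)}\le\E N_t^2\le1+K^2\sum_{s<t}\bar A(s)\le\frac{Ct}{\sqrt{\Gamma(t)}}.
\end{equation}
The first inequality is Cauchy--Schwarz. With Proposition~\ref{p.upper}, this gives $\theta(t)\asymp\sqrt{\Gamma(t)}/t$.

Since $\sum_{j<t}N_j$ has mean $t$, we have $\P(S>s)\le\theta(t)+t/s$. Conversely, $Y=\sum_{t\le j<2t}N_j$ vanishes unless $T\ge t$, and it satisfies $\E Y=t$ and $\E Y^2\le Ct^2/\theta(t)$. The Paley--Zygmund inequality, applied conditionally on $T\ge t$, gives $\P\bigl(S>t/(2\theta(t))\bigr)\ge c\,\theta(t)$. Choose $t$ of order $s^{1/2}\Gamma(s)^{1/4}$ in both bounds.
\end{proof}

For $d=2$, applying \eqref{e.second} at time $kt$ gives
\[
ckt\,(\log kt)^{-1/2}\le Ct(\log t)^{-1/2}+K^2kt\,\bar A(t).
\]
Taking $k$ large and fixed shows that $\E N_t/\E A_t\asymp(\log t)^{1/2}$, as stated in Section~\ref{ss.high}.

\section{The limiting equation}\label{s.spde}

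For the rest of the paper $d=1$. Recall from~\cite[Chapter~3]{Walsh} that if $\alpha\ge0$ is bounded and predictable, then $Z(t,x)=\int_0^t\!\int\gamma_{t-s}(x-y)\sqrt{\alpha(s,y)}\,W(ds,dy)$ has a continuous version. On bounded time intervals it satisfies, for every $q\ge2$,
\begin{equation}\label{e.holder}
\|Z(t,x)-Z(t',x')\|_{L^q(\P)}\le C_q\bigl(|t-t'|^{1/4}+|x-x'|^{1/2}\bigr).
\end{equation}

\subsection{Uniqueness in law}

Call a smooth function $U\colon\R^m\to[0,\infty)$ \defi{admissible} if $U$ and each of its derivatives is bounded on every set $[-c,\infty)^m$, and if $\partial_iU\le0$ and $\partial_i\partial_jU\ge0$ for all $i,j$. The following is the mechanism behind the comparison theorem of~\cite{CFG}.

\begin{lem}\label{l.cone}
Admissibility is preserved by products and by composition with a matrix with nonnegative entries. It is also preserved by the semigroup $Q_t$ of a diffusion $dY=\varrho(Y)\,dB$ acting on one coordinate, provided $\varrho$ is smooth, zero near $-\infty$ and constant near $+\infty$.
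\end{lem}

\begin{proof}
The first two statements follow by differentiation. For the third, let $Q_t$ act on coordinate $i$. The stochastic flow is smooth and increasing, its derivatives have bounded moments, and it preserves $[-c,\infty)$ for large $c$. Hence $Q_t$ preserves smoothness, the bounds, positivity and monotonicity in coordinate $i$. It also commutes with $\partial_j$ for $j\ne i$. This gives every required inequality except $w:=\partial_i^2Q_tU\ge0$. But $w$ solves $\partial_tw=\frac12\partial_i^2(\varrho^2w)$ with nonnegative initial data, so $w\ge0$ by the Feynman--Kac formula.
\end{proof}

\begin{prop}\label{p.unique}
Any two solutions of \eqref{e.spde} with the same $f$ have the same law.
\end{prop}

\begin{proof}
Let $u$ be a solution, and fix $\varphi\in\Phi$ supported in $(0,t_0)\times\R$. Fix $\eps>0$. In this proof $h$ is a small mesh size, $\delta=h^2/2$, $I_i=[ih,(i+1)h)$, and $\Pi$ is convolution on $\Z$ with the weights $(\frac14,\frac12,\frac14)$.

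\smallskip
\noindent\textbf{Step 1}: a lattice approximation. Set $X_0(i)=f(ih)$. For $k\delta\le t<(k+1)\delta$, put
\[
X_t(i)=X_{k\delta}(i)+h^{-1}\int_{k\delta}^t\!\int_{I_i}\one_{\{u>0\}}\,dW,\qquad H_t(i)=\eps\cosh(h/2)^{2k}\cosh(ih).
\]
At the grid times put $X_{k\delta}=\Pi X_{k\delta-}$. Note that $H_{k\delta}=\Pi H_{k\delta-}$ as well, and that $H_t(i)\le\eps e^{t/2}\cosh(ih)$. Let $\tau$ be the infimum of the times at which $|X_t(i)-u(t,y)|>H_t(i)$ for some $i$ and some $y\in I_i$. We claim that $\P(\tau\le t_0)\to0$ as $h\to0$.

The deterministic parts of $X$ and $u$ are uniformly close by the central limit theorem. The stochastic parts of $X_{k\delta}(i)$ and $u(k\delta,ih)$ are integrals of $\one_{\{u>0\}}dW$ against two kernels. During the $m$th time step before $k\delta$, these are $h^{-1}\Pi^m(i,\lfloor y/h\rfloor)$ and $\gamma_{k\delta-s}(ih-y)$. Both have integral $1$ in $y$. For $m\ge2$ they differ by at most $Ch/(m\delta)$, by the local limit theorem with error term. The step $m=1$ contributes $O(h)$ to their squared $L^2$-distance, which is therefore $O(h\log(1/h))$ in total.

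By Burkholder's inequality, the stochastic parts differ by $O(h^{1/3})$ in $L^{12}(\P)$. The same bound holds for the oscillation of $X(i)$ during one step. By \eqref{e.holder} and Kolmogorov's criterion, it also holds for the oscillation of the stochastic part of $u$ on one space-time cell. A union bound gives
\[
\P(\tau\le t_0)\le C_\eps\sum_{k\le t_0/\delta}\ \sum_ih^4\cosh(ih)^{-12}=O(h).
\]

\smallskip
\noindent\textbf{Step 2}: a comparison process. Choose a smooth $\rho\colon\R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Let $Y$ satisfy $Y_{k\delta}=\Pi Y_{k\delta-}$ and, between grid times,
\[
dY_t(i)=h^{-1/2}\rho\bigl(Y_t(i)/H_t(i)\bigr)\,dB_t(i),
\]
with independent Brownian motions. With $\varphi_k(i)=\delta h\,\varphi(k\delta,ih)$, define
\[
U_t(w)=\E\Bigl[\exp\Bigl(-\sum_{k\delta>t}\ip{Y_{k\delta},\varphi_k}\Bigr)\Bigm|Y_t=w\Bigr].
\]
This function does not depend on $u$, and it involves finitely many coordinates of $w$. By Lemma~\ref{l.cone} and backward induction it is admissible. The inequality $Y\ge-3H$ is preserved by the dynamics, so $U_t(w)\le e^{C\eps}$ when $w\ge-3H_t$. Here $C$ depends only on $\varphi$.

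\smallskip
\noindent\textbf{Step 3}: comparison. Let $X^\pm=X\pm2H$ and
\[
E^\pm_t=\exp\Bigl(-\sum_{k\delta\le t}\ip{X^\pm_{k\delta},\varphi_k}\Bigr)\,U_t(X^\pm_t).
\]
These processes do not jump at grid times. Since $u\ge0$, we have $X\ge-H$ before time $\tau$, and hence also at time $\tau$. So $0\le E^\pm\le e^{C\eps}$ up to time $\tau$. Between grid times, the coordinates of $X$ are orthogonal martingales. By It\^o's formula and the backward equation for $U$, the drift of $E^\pm$ is a positive multiple of
\[
\sum_i\partial_i^2U_t(X_t^\pm)\Bigl(h^{-1}\int_{I_i}\one_{\{u(t,y)>0\}}\,dy-\rho\bigl(X^\pm_t(i)/H_t(i)\bigr)^2\Bigr).
\]
Before $\tau$ we have $X^+\ge H$, so $\rho(X^+/H)=1$ and the drift of $E^+$ is nonpositive. If $\rho(X^-(i)/H(i))>0$, then $X(i)>H(i)$ and so $u>0$ on $I_i$. Hence the drift of $E^-$ is nonnegative.

Let $\tilde u$ be a second solution, with the corresponding $\tilde E^-$ and $\tilde\tau$. Since $U_0$ is nonincreasing,
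\[
\E E^+_{\tau\wedge t_0}\le U_0(X_0+2H_0)\le U_0(X_0-2H_0)\le\E\tilde E^-_{\tilde\tau\wedge t_0}.
\]
On $\{\tau>t_0\}$, the quantity $-\log E^\pm_{t_0}$ is within $C\eps$ of a Riemann sum for $\ip{u,\varphi}$. Letting $h\to0$ and then $\eps\to0$ gives $\E e^{-\ip{u,\varphi}}\le\E e^{-\ip{\tilde u,\varphi}}$. By symmetry equality holds. These Laplace functionals determine the law of a continuous nonnegative process.
\end{proof}

\subsection{Convergence from macroscopic initial data}

For $f\in C_c^+$, let $[f]_n$ be the configuration $x\mapsto\lfloor af(x/b)\rfloor$ on an arbitrary coset of $\Z$. Extend each $\eta_t$ to $\R$ as a step function, and set $u_n(t,x)=a^{-1}\eta_{\lfloor nt\rfloor}(bx)$.

\begin{prop}\label{p.macro}
If $\eta_0=[f]_n$, then $u_n$ converges in law in $L^2_{\rm loc}([0,\infty)\times\R)$ to a solution of \eqref{e.spde}.
\end{prop}

\begin{proof}
\textbf{Step 1}: tightness. We have $\E\eta_t(x)\le Ca$. By \eqref{e.mild} and \eqref{e.varup},
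\begin{equation}\label{e.onept}
\E\bigl(\eta_t(x)-(p_j*\eta_{t-j})(x)\bigr)^2\le C(\sqrt j+a).
\end{equation}
Since $a^2\asymp\sqrt n$, the choice $j=t$ shows that $\E u_n(t,x)^2$ is uniformly bounded on bounded time intervals.

Given two nearby points, use \eqref{e.onept} to compare both values of $u_n$ with averages over one common layer, about $\delta n$ steps earlier. The error in mean square is $O(\sqrt\delta)+o(1)$. By the local limit theorem, the two averaging kernels are close in $\ell^1$ once the distance between the points is small enough in terms of $\delta$. Hence, for each compact $\mathcal K\subset(0,\infty)\times\R$,
\begin{equation}\label{e.cont}
\lim_{r\to0}\ \limsup_{n\to\infty}\ \sup_{z,z'\in\mathcal K,\ |z-z'|\le r}\E\bigl(u_n(z)-u_n(z')\bigr)^2=0.
\end{equation}
So $u_n$ is close in mean square to its mollifications, uniformly for large $n$. Mollification is a compact operator on $L^2$ of a bounded set, and tightness follows.

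\smallskip
\noindent\textbf{Step 2}: the martingale problem. Put $\alpha_n(t,x)=\sigma^{-2}V(\eta_{\lfloor nt\rfloor}(bx))$, a bounded function. For $\psi\in C_c^\infty(\R)$ let $\psi_n=\psi(\cdot/b)$. Then
\[
\ip{\eta_{s+1}-\eta_s,\psi_n}=\ip{\eta_s,P\psi_n-\psi_n}+\ip{\zeta_s,\psi_n},\qquad P\psi_n-\psi_n=\frac{\psi''(\cdot/b)+o(1)}{2n}.
\]
Divide by $L$, sum over $s<\lfloor nt\rfloor$, and split the noise as in \eqref{e.noise}. The second sum in \eqref{e.noise} yields a martingale of variance $O(L^{-2}nb^{-2}L)=o(1)$. The first yields a martingale $M^n_t(\psi)$ with jumps of size $O(b/L)=o(1)$. Because $\sigma^2nb=L^2$, its predictable bracket is $\int_0^t\!\int\alpha_n\psi^2+o(1)$. Such martingales are tight with continuous limits~\cite[Theorem~VI.4.13]{JS}, and they have bounded moments of all orders.

Pass to a subsequence along which $u_n$, $\alpha_n$ (in the weak-$*$ topology) and $M^n(\psi)$, for $\psi$ in a countable dense set, converge jointly in law. In the filtration generated by the limits $u$, $\alpha$, $M$, each $M(\psi)$ is a continuous martingale with bracket $\int_0^t\!\int\alpha\psi^2$. Moreover, for almost every $t$,
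\[
\ip{u(t),\psi}=\ip{f,\psi}+\int_0^t\ip{u(s),\tfrac12\psi''}\,ds+M_t(\psi).
\]
As usual (see~\cite{Walsh,Shiga}), on an enlarged space there is a white noise $W$ with $M_t(\psi)=\int_0^t\!\int\psi\sqrt\alpha\,dW$. The difference between $u$ and $\gamma_t*f+Z$, with $Z$ as in \eqref{e.holder}, solves the heat equation with zero data and has bounded second moments. It therefore vanishes, and we take $u=\gamma_t*f+Z$, which is continuous and nonnegative. It remains to show that $\alpha=\one_{\{u>0\}}$ almost everywhere.

\smallskip
\noindent\textbf{Step 3}: $\alpha=1$ on $\{u>0\}$. Let $\chi$ be bounded, Lipschitz and zero near $0$, and let $\psi\in C_c((0,\infty)\times\R)$. It suffices to show that $\iint(\alpha_n-1)\chi(u_n)\psi\to0$ in probability, since $\chi(u_n)$ converges strongly and $\alpha_n$ weakly. Where $\chi(u_n)\ne0$ we have $\eta\ge ca\to\infty$. By Lemma~\ref{l.nondeg}(2), we thus need only show that, for each $\omega$,
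\[
\frac1{nb}\sum_{s,x}\psi(s/n,x/b)\,\chi\bigl(\eta_s(x)/a\bigr)\,\omega^{\eta_{s+1}(x+y_\omega)}\longrightarrow0.
\]
Here \eqref{e.cont} was used to move the argument of $\chi$ by one step. Given $\F_s$, the terms in layer $s$ have mean $o(1)$ uniformly, by the same lemma. They are also dependent only within a bounded range. So each layer contributes $o(b)$ in $L^2$, as required.

\smallskip
\noindent\textbf{Step 4}: $\alpha=0$ on $\{u=0\}$. Let $I(t,x)=\one_{\{u(t,x)=0\}}$, and let $\int_{\mathcal K}$ denote integration in $(t,x)$ over a compact subset of $(0,\infty)\times\R$. Put
\[
Z_\delta(t,x)=u(t+\delta,x)-(\gamma_\delta*u(t))(x).
\]
Given the past at time $t$, this variable is centered, and $\E Z_\delta^4\le C\delta$. Since $u\ge0$, its negative part is at most $\gamma_\delta*u(t)$. Hence $\E[I|Z_\delta|]\le2\E[I\cdot(\gamma_\delta*u(t))]$. Also
\[
I(t,x)\,u(t,x+y)\le|I(t,x+y)-I(t,x)|\,|u(t,x+y)-u(t,x)|.
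\]
By Cauchy--Schwarz and \eqref{e.holder},
\[
\int_{\mathcal K}\E[I|Z_\delta|]\le C\int\gamma_\delta(y)|y|^{1/2}\Bigl(\int_{\mathcal K}\E|I(t,x+y)-I(t,x)|^2\Bigr)^{1/2}dy=o(\delta^{1/4}),
\]
because translation is continuous in $L^2$. Interpolating with the fourth moment bound gives $\int_{\mathcal K}\E[IZ_\delta^2]=o(\delta^{1/2})$. On the other hand,
\[
\E[IZ_\delta^2]=\E\Bigl[I(t,x)\int_0^\delta\!\!\int\gamma_{\delta-r}(y)^2\alpha(t+r,x+y)\,dy\,dr\Bigr].
\]
The kernel here has mass $\sqrt{\delta/\pi}$, and after normalization it is an approximate identity. Therefore $\int_{\mathcal K}\E[I\alpha]=0$.

Thus every subsequential limit solves \eqref{e.spde}, and Proposition~\ref{p.unique} completes the proof.
\end{proof}

\section{The excursion measure}\label{s.exc}

\subsection{From macroscopic data to one grain}

For $\varphi\in\Phi$ define $G_n(\eta,\varphi)=\E_\eta[1-e^{-\ip{\mu_n,\varphi}}]$. We omit $\varphi$ when it is fixed, and constants may then depend on it. By Proposition~\ref{p.macro},
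\begin{equation}\label{e.Gconv}
G_n([f]_n)\to\G(f).
\end{equation}
Lemma~\ref{l.split} shows that $G_n$ is nondecreasing and subadditive in $\eta$. An exponential moment bound for the walk with steps $p$ gives $G_n(\delta_x)\le\E_{\delta_x}\ip{\mu_n,\varphi}\le CL^{-1}e^{-|x|/b}$. Hence
\begin{equation}\label{e.lip}
|G_n(\eta)-G_n(\eta')|\le\frac CL\sum_x|\eta(x)-\eta'(x)|\,e^{-|x|/b}.
\end{equation}
Since $\varphi$ is Lipschitz and $\E_\eta N_t=|\eta|$, we also have, for $k\le n$,
\begin{equation}\label{e.shift}
|G_n(\delta_x)-G_n(\delta_0)|\le\frac{C|x|}{bL},\qquad|G_n(\eta)-\E_\eta G_n(\eta_k)|\le\frac{Ck|\eta|}{nL}.
\end{equation}
Let $\lambda_r(\varphi)$ be the supremum of $\G(f,\varphi)/\|f\|_1$ over nonzero $f\in C_c^+$ supported in $[-r,r]$. Put $\lambda(\varphi)=\lim_{r\downarrow0}\lambda_r(\varphi)$. These quantities are finite and depend only on \eqref{e.spde}.

\begin{lem}\label{l.unif}
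Fix $r,M>0$. Uniformly over configurations $\eta$ supported in $[-rb,rb]$ with $|\eta|\le ML$, we have $G_n(\eta)\le\lambda_{2r}|\eta|/L+o(1)$.
\end{lem}

\begin{proof}
Take any sequence of such configurations. Along a subsequence, the measures $L^{-1}\sum_x\eta(x)\delta_{x/b}$ converge to a measure $\nu$ on $[-r,r]$. Fix $\delta\in(0,1)$ and let $k=\lfloor\delta n\rfloor$. Since $\E_\eta\eta_s(y)\le CML(1+s)^{-1/2}$, equations \eqref{e.mild} and \eqref{e.varup} give
\[
\E_\eta\bigl(\eta_k(x)-(p_k*\eta)(x)\bigr)^2\le C\sqrt k+CML/\sqrt k\le(C\sqrt\delta+o(1))\,a^2.
\]
By the local limit theorem, $a^{-1}(p_k*\eta)(x)-(\gamma_\delta*\nu)(x/b)\to0$ uniformly in $x$. Let $f_\delta$ be $\gamma_\delta*\nu$ multiplied by a continuous cutoff which equals $1$ on $[-\frac32r,\frac32r]$ and vanishes outside $[-2r,2r]$. By \eqref{e.shift}, \eqref{e.lip} and \eqref{e.Gconv},
\[
\limsup G_n(\eta)\le\G(f_\delta)+C\bigl(M\delta+\delta^{1/4}+\|\gamma_\delta*\nu-f_\delta\|_1\bigr).
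\]
The first term is at most $\lambda_{2r}|\nu|$, and the second tends to $0$ with $\delta$.
\end{proof}

\begin{prop}\label{p.laplace}
For every $\varphi\in\Phi$, we have $L\,G_n(\delta_0,\varphi)\to\lambda(\varphi)$. The functional $\lambda$ is not identically zero.
\end{prop}

\begin{proof}
Let $f$ be supported in $[-r,r]$. Subadditivity and \eqref{e.shift} give
\[
G_n([f]_n)\le|[f]_n|\,\bigl(G_n(\delta_0)+Cr/L\bigr).
\]
Since $|[f]_n|/L\to\|f\|_1$, we get $\lambda_r\le\liminf LG_n(\delta_0)+Cr$. Hence $\lambda\le\liminf LG_n(\delta_0)$.

For the converse, run the avalanche from $\delta_0$ up to layer $k=\lfloor\eps n\rfloor$. By \eqref{e.shift}, replacing $LG_n(\delta_0)$ by $L\,\E G_n(\eta_k)$ costs $C\eps$. By \eqref{e.lip} and Chebyshev's inequality, deleting the grains outside $[-rb,rb]$ costs $C\eps/r^2$. The event $N_k>ML$ contributes at most $L\,\P(N_k>ML)\le1/M$, and the event $N_k=0$ contributes nothing. On the remaining event we apply Lemma~\ref{l.unif}. Since $\E N_k=1$, this yields
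\[
LG_n(\delta_0)\le\lambda_{2r}+o(1)\,L\theta(k)+C\eps+C\eps/r^2+1/M.
\]
By Proposition~\ref{p.upper}, $L\theta(k)\le C\eps^{-3/4}$. Let $n\to\infty$, then $M\to\infty$, then $\eps\to0$, and finally $r\to0$.

Subadditivity and equicontinuity in $x$ now give $\G(f,\varphi)\le\int f(x)\,\lambda(\varphi(\cdot,\cdot+x))\,dx$. If $\lambda$ were identically zero, every solution of \eqref{e.spde} would vanish. This contradicts continuity at $t=0$ when $f\ne0$.
\end{proof}

\begin{lem}\label{l.exc}
If $0\ne f\in C_c^+$ is supported in $[-r,r]$, then $\bigl|\G(f)/\|f\|_1-\lambda\bigr|\le C(r+\|f\|_1)$.
\end{lem}

\begin{proof}
The upper bound on $\G(f)$ was obtained in the previous proof. As $\G$ and $\lambda$ do not depend on the rule, we may prove the lower bound using the directed Manna model. In that model
\[
\Var\ip{\Xi_m,\psi}=\one_{\{m\text{ odd}\}}\ip{p,\psi}^2+m\bigl(\ip{p,\psi^2}-\ip{p,\psi}^2\bigr),
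\]
which is subadditive in $m$.

Use Lemma~\ref{l.split} repeatedly to split the avalanche from $[f]_n$ into avalanches of single grains. This splits $X=\ip{\mu_n,\varphi}$ as $\sum_iX_i$. By \eqref{e.mild}, $X-\E X=\sum_t\ip{\zeta_t,\psi_t}$ for deterministic functions $\psi_t$. So $\Var X$ is a sum of expectations of subadditive functions of the $\eta_t(x)$. The same formula holds for each $X_i$, and therefore $\Var X\le\sum_i\Var X_i$. It follows that $\sum_{i\ne j}\E X_iX_j\le(\E X)^2\le C\|f\|_1^2+o(1)$. Bonferroni's inequality gives
\[
1-e^{-X}\ge\sum_i(1-e^{-X_i})-\sum_{i<j}X_iX_j.
\]
Taking expectations and using \eqref{e.shift} and Proposition~\ref{p.laplace}, we obtain $\G(f)\ge\|f\|_1(\lambda-Cr)-C\|f\|_1^2$.
\end{proof}

\subsection{The scaling limit and the exponents}\label{ss.final}

\begin{proof}[Proof of Theorems~\ref{t.exp} and~\ref{t.limit}]
Let $\nu_n$ be $L$ times the law of $\mu_n$, for $\eta_0=\delta_0$. By Proposition~\ref{p.upper} and the identity $\E\eta_j=p_j$, for all $t>0$,
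\begin{equation}\label{e.nu}
\begin{gathered}
\nu_n(T(\mu)>t)\le Ct^{-3/4},\qquad\int\mu([0,t]\times\R)\,d\nu_n\le t+\tfrac1n,\\
\int\!\!\int_{[0,t]\times\R}x^2\,d\mu\,d\nu_n\le t\bigl(t+\tfrac1n\bigr).
\end{gathered}
\end{equation}

\smallskip
\noindent\textbf{Step 1}: convergence. Put $\tilde\nu_n=(1-e^{-|\mu|})\nu_n$. The first two bounds in \eqref{e.nu}, with $t=\eps^{4/7}$, give
\[
\int(|\mu|\wedge\eps)\,d\nu_n\le C\eps^{4/7}+1/n.
\]
So the total masses of the $\tilde\nu_n$ are bounded, and no limit point charges $0$. The set of $\mu$ supported in $[0,t]\times\R$ with $\int(1+x^2)\,d\mu\le M$ is compact. Hence \eqref{e.nu} also shows that $(\tilde\nu_n)$ is tight.

Write a limit point as $(1-e^{-|\mu|})\NN$. Along the corresponding subsequence, $\int F\,d\nu_n\to\int F\,d\NN$ for every continuous $F$ with $|F|\le C(|\mu|\wedge1)$. By Proposition~\ref{p.laplace},
\[
\int\bigl(1-e^{-\ip{\mu,\varphi}}\bigr)\,d\NN=\lambda(\varphi),\qquad\varphi\in\Phi.
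\]
This determines $\NN$, because for each $\varphi_0\in\Phi$ the finite measure $(1-e^{-\ip{\mu,\varphi_0}})\NN$ has Laplace functional $\lambda(\varphi+\varphi_0)-\lambda(\varphi_0\cdot0+\varphi)=\lambda(\varphi+\varphi_0)-\lambda(\varphi)$. Thus the whole family converges, and $\NN$ is nonzero and independent of the rule. This proves part (1) of Theorem~\ref{t.limit}. Part (3) is Lemma~\ref{l.exc}.

\smallskip
\noindent\textbf{Step 2}: self-similarity. For $c>0$, the measure $\mu_{cn}$ is obtained from $\mu_n$ by the map $(t,x)\mapsto(t/c,x/\sqrt c)$ followed by multiplication by $c^{-7/4}$. Replacing $n$ by $cn$ multiplies $L$ by $c^{3/4}$. Letting $n\to\infty$, we find
\[
\NN(T(\mu)>t)=c_T\,t^{-3/4},\qquad\NN(|\mu|>s)=c_S\,s^{-3/7},
\]
with $c_T$ and $c_S$ as defined in Theorem~\ref{t.limit}. We have $0<c_S<\infty$, since $(1-e^{-|\mu|})\NN$ is finite and nonzero.

The functions $T(\mu)$ and $\mu([0,t)\times\R)$ are lower semicontinuous. So \eqref{e.nu} gives $c_T<\infty$, and it shows that $\mu(\{0\}\times\R)=0$ for $\NN$-almost every $\mu$. In particular $c_T>0$.

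Since $\NN(|\mu|=1)=0$, we get $L\,\P(S>nL)\to c_S$. With $s=nL=\kappa n^{7/4}$ we have $L=\kappa^{4/7}s^{3/7}$. This is the second statement of Theorem~\ref{t.exp}.

\smallskip
\noindent\textbf{Step 3}: the duration. For bounded continuous $F\ge0$, lower semicontinuity gives
\begin{equation}\label{e.lsc}
\liminf\int_{\{T(\mu)>1\}}F\,d\nu_n\ge\int_{\{T(\mu)>1\}}F\,d\NN.
\end{equation}
For the reverse bound we must exclude avalanches that survive with very little mass. Fix $\delta,\eps>0$. The set $\mathcal C=\{\mu\mid\mu([1,1+\delta]\times\R)\ge\eps\}$ is closed and bounded away from $0$. So
\[
\limsup\nu_n(\mathcal C)\le\NN(\mathcal C)\le\NN(T(\mu)\ge1)=c_T.
\]
If $\mu_n\notin\mathcal C$ and $n$ is large, some layer $j\in[n,(1+\delta)n]$ has $N_j\le2\eps L/\delta$. Apply the strong Markov property at the first such layer. By \eqref{e.sub} and Proposition~\ref{p.upper},
\[
L\,\P\bigl(T>(1+2\delta)n,\ \mu_n\notin\mathcal C\bigr)\le L\,\theta(n)\cdot\frac{2\eps L}\delta\,\theta(\lfloor\delta n\rfloor)\le C\eps\delta^{-7/4}.
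\]
Letting $\eps\to0$ gives $\limsup L\,\P(T>(1+2\delta)n)\le c_T$. Replace $n$ by $n/(1+2\delta)$ and let $\delta\to0$. Together with \eqref{e.lsc} for $F=1$, this shows that $L\,\P(T>n)\to c_T$, which is the first statement of Theorem~\ref{t.exp}.

Finally, the convergence of total masses and \eqref{e.lsc} imply that the restriction of $\nu_n$ to $\{T(\mu)>1\}$ converges weakly to that of $\NN$. This is part (2) of Theorem~\ref{t.limit}.
\end{proof}

\end{document}
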